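\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\sect}[1]{\vskip .8cm\noindent{\bf #1}\par\nobreak\medskip}
\newcommand{\subs}[1]{\vskip .4cm\noindent{\bf #1}\par\nobreak\smallskip}

\begin{document}
\title{Nonlinearizing linear equations down to the scaling threshold:
sharp well-posedness of the AKNS hierarchy and its nonholonomic deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\noindent Running Title: {\it Sharp well-posedness of the AKNS hierarchy}

\begin{abstract}
We show that every real entire dispersion relation nonlinearizes to a global
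continuous AKNS flow on $H^s(\R)$, for all $s>-\frac12$, for data of any size, and
in both the focusing and the defocusing case. In particular every equation of the
NLS and mKdV hierarchies is globally well-posed in this range, which is optimal.
This was known for the equations of order two and three. For Kundu's two-fold
hierarchy of nonholonomic deformations we prove global well-posedness at all
orders, on an explicit invariant residual subset of $H^s(\R)$. The proof rests on
the holomorphy of the time evolution matrix in the spectral parameter and uses no
dispersive estimate.
\end{abstract}

\sect{I. INTRODUCTION}

Half a century of work on integrable systems has made it easy to write down
infinite hierarchies of integrable equations. A more basic question has been
settled only for their first members: {\it for which initial data does such an
equation define a motion?}

Kundu \cite{Ku} obtains the equations of Ablowitz, Kaup, Newell and Segur (AKNS)
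\cite{AKNS} by nonlinearizing linear equations through dimensional analysis. By
admitting negative powers of the spectral parameter, he attaches to the equation
of each order $N$ a nonholonomic deformation of each order $n$. This two-fold
hierarchy contains the nonlinear Schr\"odinger (NLS), modified Korteweg--de Vries
(mKdV) and sine-Gordon (SG) equations, as well as the NLS--Maxwell--Bloch system
of doped optical fibers. He constructs Lax pairs and solitons, but does not treat
the Cauchy problem.

Dimensional analysis also suggests an answer to our question. The field has
dimension $L^{-1}$ in every equation of the hierarchy, so the scale invariant
Sobolev index is $-\frac12$ whatever $N$ may be. Harrop-Griffiths, Killip and
Vi\c san \cite{HKV} proved well-posedness in $H^s(\R)$ for all $s>-\frac12$ when
$n=0$ and $N=2,3$. For higher $N$ the known thresholds are positive and grow
linearly with $N$ \cite{Ad,Gr}. For the deformed hierarchy we know of no general
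well-posedness theorem.

We prove here that the threshold is $-\frac12$ for every $N\ge2$. More generally,
the additive group of all real entire functions acts continuously on $H^s(\R)$,
and the polynomials give the AKNS flows. Allowing a singularity at the origin, we
obtain all the nonholonomic deformations on a residual set of data, described by
one condition on the transmission coefficient.

Like \cite{KV,HKV}, we approximate a given flow by simpler commuting flows. The new
step is the comparison of two approximations. They are intertwined by a matrix
$T(x,\la)$ that is holomorphic in a large disc of the $\la$-plane, {\it across the
real axis}. Off the real axis $T$ is a quotient of Jost matrices, and so it obeys
bounds that do not involve the equation. Subharmonicity carries these bounds to the
center of the disc, where they say that the two fields are close. The nonlinear
terms of the equation are never estimated, which is why its order plays no role.

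Sec.~II sets up the scheme and states the results. The undeformed flows are
constructed in Sec.~III and the deformed ones in Sec.~IV. Sec.~V gives examples and
shows that the threshold is optimal. Sec.~VI relates the results to earlier work,
and Sec.~VII concludes.

\sect{II. THE NONLINEARIZATION SCHEME}

\subs{A. The two-fold hierarchy}

Let $\nu=1$ (focusing) or $\nu=-1$ (defocusing), and put
\[
U(\la)=i\la\sigma_3+iQ,\qquad Q=\begin{pmatrix}0&q\\ r&0\end{pmatrix},\qquad r=\nu\bar q .
\]
There is a unique formal series $\mathcal P=\sigma_3+\sum_{j\ge1}\la^{-j}P_j$ with
$\mathcal P_x=[U,\mathcal P]$ and $\mathcal P^2=I$ whose coefficients $P_j$ are
differential polynomials vanishing at $q=0$. Let $V_k$ be the polynomial part of
$i\la^k\mathcal P$, and let $X_k(q)=2i(P_{k+1})_{12}$. Given real continuous
functions $c_{-n}(t),\dots,c_N(t)$, set
\begin{equation}\label{V}
V=\sum_{k=0}^Nc_kV_k+i\sum_{j=1}^n\la^{-j}G^{(j)} .
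\end{equation}
The flatness condition $U_t-V_x+[U,V]=0$ gives
\begin{equation}\label{sys}
q_t=\sum_{k=0}^Nc_kX_k(q)-2iG^{(1)}_{12},\qquad
G^{(j)}_x=i[Q,G^{(j)}]+i[\sigma_3,G^{(j+1)}],\qquad G^{(n+1)}=0,
\end{equation}
together with the matching equation for $r$. Up to a factor $2$ in $G^{(j)}$, this
is the two-fold hierarchy of \cite{Ku}. By a {\it classical solution} we mean a
solution of the flatness condition with $q\in C^1_tH^\infty$ and
$G^{(j)}-c_{-j}\sigma_3\in C_tH^1$. The linearized system multiplies the mode
$e^{2i\la x}$ by $e^{2i\theta(t,\la)}$, where
\begin{equation}\label{theta}
\theta(t,\la)=\sum_{k=-n}^N\la^k\int_0^tc_k(t')\,dt' .
\end{equation}
A {\it phase} is a holomorphic function $\theta(\la)$ with
$\theta(\bar\la)=\overline{\theta(\la)}$. Phases carry the topology of locally
uniform convergence.

\subs{B. The Jost matrix of a rough field}

Fix $s>-\frac12$. Put $s_0=s$ if $s<0$ and $s_0=-\frac1{16}$ otherwise, and write
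$H=H^{s_0}(\R)$, $\beta=(1+2s_0)/4$ and $y=\operatorname{Im}\la$. The Fourier
transform is unitary. Constants may depend on $s$.

We use three facts about products. First, $H^\gamma$ multiplies $H$ for
$\gamma>\frac12$. Second, indicators of intervals are uniformly bounded multipliers
of $H^{-s_0}$ \cite{St}. Hence for $f\in H^{1+s_0}$ and $g\in H$ the primitive
$\int_x^\infty fg$ is bounded by $C\|f\|_{H^{1+s_0}}\|g\|_H$; by density it is
continuous and has limits at $\pm\infty$. Third,
\begin{equation}\label{prod}
\|fg\|_H\le C\big(L\|f\|_\infty+L^{-\beta}\|f_x\|_H\big)\|g\|_H\qquad(L\ge1).
\end{equation}
To see this, split $f$ at frequency $L$. The low part has Lipschitz norm at most
$CL\|f\|_\infty$. The high part has norm at most $CL^{-\beta}\|f_x\|_H$ in
$H^{1+s_0-\beta}$, and $1+s_0-\beta>\frac12$.

Let $\B$ be the space of continuous $2\times2$ matrix functions of $x$ that have
limits at $\pm\infty$ and finite norm
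\[
\|A\|=\sup_x|A(x)|+\|[\sigma_3,A]\|_{L^2},
\]
where $|\cdot|$ is the operator norm. It is a Banach algebra, since
$[\sigma_3,\cdot]$ is a derivation. By (\ref{prod}),
$\B^1=\{A\in\B:A_x\in H\}$ is an algebra too, and the Leibniz rule holds in it by
mollification. We measure the distance to the identity by
\[
\ell(A)=\log(1+\|A-I\|),\qquad\text{so that}\qquad \ell(AB)\le\ell(A)+\ell(B).
\]
If $A(\la)\in\B$ is holomorphic, then $\log\|A-I\|$ is subharmonic, and therefore so
is $\ell(A)$.

\begin{lemma}\label{jost}
For $q\in H$ and $y>0$, the equation $M_x=UM-i\la M\sigma_3$ has exactly one solution
$M\in\B^1$ whose first column tends to $e_1$ at $+\infty$ and whose second column
tends to $e_2$ at $-\infty$. It is holomorphic in $\la$, and Lipschitz in $q$ on
bounded sets. If $\|q\|_H\le R$, $K\ge K_0(R)\ge1$ and $|\la|\le4K$, then
\begin{equation}\label{Mbound}
\ell(M(\la))\le C\delta_K\,\frac K{|y|},\qquad \delta_K=RK^{-\frac12-s_0}.
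\end{equation}
\end{lemma}

\begin{proof}
The scaling $q\mapsto K^{-1}q(\cdot/K)$, $\la\mapsto\la/K$ produces a field of norm
at most $\delta_K$, and undoing it does not increase norms in $\B$. So we may take
$K=1$ and $\|q\|_H\le\delta$, with $\delta$ small.

At $\la=i\ka$ we look for the first column $m=(m_1,m_2)$ in the form
\begin{equation}\label{ric}
m_1=\exp\Big(-i\int_x^\infty qw\Big),\quad m_2=wm_1,\qquad
w=\G(ir-iqw^2),\quad \G=(\partial_x-2\ka)^{-1}.
\end{equation}
For $\ka=1$ the equation for $w$ is a contraction on a ball of radius $C\delta$ in
$H^{1+s_0}$. The second column is found in the same way. This gives a solution
$M_0\in\B^1$ at $\la=i$, Lipschitz in $q$, with $\|M_0-I\|\le C\delta$.

For general $|\la|\le4$ write $M=M_0F$. The equation becomes
\[
F_x=i\la[\sigma_3,F]+WF,\qquad W=i(\la-i)M_0^{-1}[\sigma_3,M_0].
\]
The $L^2$ norm of $W$ is $O(\delta)$. Its diagonal entries are multiples of the
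product of the off-diagonal entries of $M_0$, so their $L^1$ norm is $O(\delta^2)$.
We remove them by integrating factors of size $1+O(\delta^2)$. The first column
then solves $f_1'=W_1f_2$, $f_2'=-2i\la f_2+W_2f_1$, with $\|W_j\|_2\le C\delta$.
Its bounded normalized solutions are exactly the solutions of
\[
f_2(x)=-\int_x^\infty e^{2i\la(x'-x)}W_2f_1\,dx',\qquad f_1(x)=1-\int_x^\infty W_1f_2\,dx'.
\]
Eliminating $f_2$ gives a Volterra equation whose kernel is dominated by
$|W_2(x')|\int_{-\infty}^{x'}e^{-2y(x'-z)}|W_1(z)|\,dz$. This function has integral
at most $C\delta^2/y$. So the solution exists, is unique, and satisfies
\[
\|f_1-1\|_\infty\le e^{C\delta^2/y}-1,\qquad
\|f_2\|_\infty+\|f_2\|_2\le C\delta y^{-1}\|f_1\|_\infty .
\]
The second column is similar. Hence $\ell(F)\le C\delta/y$ and $F_x\in L^2$. The
Volterra series also gives the dependence on $\la$ and $q$. By uniqueness, $M$ does
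not depend on the choice of $K$.
\end{proof}

Put $A^\sharp(\la)=S\overline{A(\bar\la)}S^{-1}$, where
$S=\left(\begin{smallmatrix}0&1\\-\nu&0\end{smallmatrix}\right)$. Then $U^\sharp=U$,
and we define $M=M^\sharp$ for $y<0$. The determinant $a(\la)=\det M$ does not depend
on $x$; it is the reciprocal of the transmission coefficient. For $y>0$ the function
$E=|m_1|^2+\nu|m_2|^2$ satisfies
\[
E_x=4\nu y|m_2|^2,\qquad E(+\infty)=1,\qquad E(-\infty)=|a|^2 .
\]
Thus $E\le1$ if $\nu=1$, and $E\ge1$ if $\nu=-1$. Integrating $E_x/E$ and using
$E\le|m|^2$, we get
\begin{equation}\label{energy}
\int\frac{|m_2|^2}{|m|^2}\,dx\le\frac{\alpha(\la)}{2y},\qquad
\alpha(\la):=-\nu\log|a(\la)|\ge0 .
\end{equation}
The same statements hold for the second column, with the two entries interchanged.

In the upper half-plane $\alpha$ is superharmonic, and it is harmonic if $\nu=-1$.
Any nonnegative superharmonic function $h$ there, extended by $h(\bar\la)=h(\la)$,
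satisfies
\begin{equation}\label{mean}
\ka^{-2}\int_{|\la|<4\ka}h\,dA\le Ch(i\ka)\qquad(\ka>0).
\end{equation}
This is the mean value inequality on the unit disc, written in the variable
$(\la-i\ka)/(\la+i\ka)$.

\subs{C. Linked fields and statement of the results}

We say that $\tilde q$ is {\it linked to $q$ by the phase $\theta$ on the open set
$\Omega$} if both fields have the same function $a$, and
\begin{equation}\label{T}
T(\la)=\tilde M(\la)\,e^{i\theta(\la)\sigma_3}M(\la)^{-1}
\end{equation}
extends to a holomorphic $\B$-valued function on $\Omega$. Here $T$ is defined at
first for nonreal $\la$ with $a(\la)\ne0$, and tildes refer to $\tilde q$. We have
$\det T=1$ and $T^\sharp=T$. Links can be inverted and composed: the matrices
multiply and the phases add. The next lemma shows that a link is an integrated form
of the flatness condition.

\begin{lemma}\label{flat}
Let $q\in C^1_tH$, and let $V\in C_t\B^1$ be holomorphic in $\la\in\Omega$, where
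$\C\setminus\Omega$ is finite. Suppose that $U_t-V_x+[U,V]=0$ and that
$V\to i\theta_t\sigma_3$ as $x\to\pm\infty$, where $\theta(t,\cdot)$ is a phase and
$\theta(0,\cdot)=0$. Then $q(t)$ is linked to $q(0)$ by $\theta(t,\cdot)$ on $\Omega$,
and $T_t=VT$, $T(0)=I$.
\end{lemma}

\begin{proof}
Solve $T_t=VT$, $T(0)=I$ in $\B^1$. The solution is holomorphic on $\Omega$ and tends
to $e^{i\theta\sigma_3}$ as $x\to\pm\infty$. By flatness, $D=T_x-U(t)T+TU(0)$
satisfies $D_t=VD$ in $H$, so $D=0$. Hence $TM(0)e^{-i\theta\sigma_3}$ solves the
Jost equation of $q(t)$, and it has the same limits at $\pm\infty$ as $M(0)$. By
Lemma~\ref{jost} it equals $M(t)$. Taking determinants at $+\infty$ shows that $a$
is conserved.
\end{proof}

\begin{theorem}\label{t1}
Let $\nu=\pm1$ and $s>-\frac12$. For every entire phase $\theta$ and every
$q\in H^s$ there is exactly one $\Phi_\theta q\in H^s$ linked to $q$ by $\theta$ on
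$\C$. The map $(\theta,q)\mapsto\Phi_\theta q$ is continuous into $H^s$, and
$\Phi_{\theta+\theta'}=\Phi_\theta\Phi_{\theta'}$. The norm
$\|\Phi_\theta q\|_{H^s}$ is bounded in terms of $\|q\|_{H^s}$ alone.
\end{theorem}

The deformations have a pole at $\la=0$, in the continuous spectrum, and we impose a
condition there. Let $\A^s$ be the set of $q\in H^s$ such that
\begin{equation}\label{adm}
\liminf_{\rho\downarrow0}\rho\,\alpha(i\rho)=0\quad\text{if }\nu=1,\qquad\qquad
\liminf_{\rho\downarrow0}\alpha(i\rho)<\infty\quad\text{if }\nu=-1 .
\end{equation}
For $q\in L^1$ the function $a$ is continuous up to the real axis. So for $\nu=-1$
the set $\A^s$ contains all of $L^1\cap H^s$. For $\nu=1$ it contains every
$q\in L^1\cap H^s$ with $a(0)\neq0$. It also contains every exponentially decaying
$q\in H^s$, because $a$ is then holomorphic at $0$.

\begin{theorem}\label{t2}
Theorem~\ref{t1} remains true for all phases holomorphic on $\C^*=\C\setminus\{0\}$,
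with links on $\C^*$, if $H^s$ is replaced by $\A^s$. The set $\A^s$ contains a dense
$G_\delta$ subset of $H^s$.
\end{theorem}

\begin{theorem}\label{t3}
Let $\nu=\pm1$, and let $\theta(t)$ be given by (\ref{theta}).

(a) Let $n=0$. Every $q_0\in H^\infty$ gives a unique global classical solution of
(\ref{sys}), namely $\Phi_{\theta(t)}q_0$. For every $s>-\frac12$ the solution map
extends uniquely to a continuous map $\R\times H^s\to H^s$.

(b) Let $n\ge1$ and $s>-\frac12$. Every classical solution with $q(0)\in\A^s$ has
$q(t)=\Phi_{\theta(t)}q(0)$. Global classical solutions exist for a set of data in
$\A^s$ that is dense in $H^s$. The solution map extends uniquely to a continuous map
$\R\times\A^s\to\A^s$.

(c) If $N\geq2$ and $s\le-\frac12$, the solution map of $q_t=X_N(q)$ has no
continuous extension $\R\times H^s\to H^s$.
\end{theorem}

\subs{D. Isospectral sets}

Call $\K\subset H^s$ {\it equicontinuous} if
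$\int_{|\xi|>K}\langle\xi\rangle^{2s}|\hat q|^2\,d\xi\to0$ as $K\to\infty$, uniformly
on $\K$. Compact sets have this property. On a bounded equicontinuous set, sequences
that are Cauchy in $H^{-1}$ are Cauchy in $H^s$. Let $\K^*$ be the set of all fields
in $H$ that share their function $a$ with some member of $\K$. The following lemma is
a variant of the conservation laws of \cite{KT,KVZ,HKV}. We prove it because we need
it for whole isospectral sets.

\begin{lemma}\label{iso}
If $\K$ is bounded in $H^s$, then so is $\K^*$. If $\K$ is also equicontinuous, then
so is $\K^*$.
\end{lemma}

\begin{proof}
Put $\|q\|_K^2=\int(K^2+\xi^2)^{s_0}|\hat q|^2d\xi$ and
$d(K)=K^{-\frac12-s_0}\|q\|_K$. The latter is the $H$-norm of the rescaled field. It
is continuous in $K$ and decreases to $0$. If $d(\ka)$ is small, then (\ref{ric})
gives $\log a(i\ka)=-i\int qw$, and hence
\begin{equation}\label{exp}
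\alpha(i\ka)=\int\frac{2\ka|\hat q(\xi)|^2}{4\ka^2+\xi^2}\,d\xi+\mathcal E(\ka),\qquad
|\mathcal E(\ka)|\le\Big|\int(\G^{t}q)\,qw^2\,dx\Big|\le Cd(\ka)^4 .
\end{equation}
Here $\G^t$ is the transpose of $\G$, and the last bound follows by scaling to
$\ka=1$.

{\it The index $s_0$.} Multiply (\ref{exp}) by $\ka^{2s_0}$ and integrate over
$\ka>K$. The first term gives a quantity comparable to $\|q\|_K^2$, and the error is
at most $Cd(K)^2\|q\|_K^2$. So for a small constant $\delta_0$,
\[
\int_K^\infty\ka^{2s_0}\alpha(i\ka)\,d\ka\asymp\|q\|_K^2\qquad\text{whenever }d(K)\le\delta_0 .
\]
Let $\tilde q$ have the same $a$ as $q\in\K$. Choose $K_1$ so that $d(K_1)$ is much
smaller than $\delta_0$ for all $q\in\K$. For $K\ge K_1$, the inequality
$\tilde d(K)\le\delta_0$ then implies $\tilde d(K)\le Cd(K)\le\delta_0/2$. It holds
for large $K$, and so by continuity for all $K\ge K_1$. Therefore
$\|\tilde q\|_K\le C\|q\|_K$ for $K\ge K_1$. A bounded subset of $H$ is
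equicontinuous exactly when $\|q\|_K\to0$ uniformly, so the lemma is proved for
$s<0$.

{\it The indices $s\ge0$.} For an integer $J\ge1$ define $b_j$ by
\[
\varphi(u)=\frac{u^{2J}}{\prod_{j=1}^{J+1}(4j^2+u^2)}=\sum_{j=1}^{J+1}b_j\frac{2j}{4j^2+u^2}.
\]
Expanding at $u=0$ gives $\sum b_jj^{-l}=0$ for odd $l\le2J-1$. We claim that for
large $\ka$
\begin{equation}\label{Lam}
\Lambda(\ka):=\sum_jb_j\alpha(ij\ka)=\ka^{-1}\int\varphi(\xi/\ka)|\hat q|^2d\xi+O(\ka^{-p}),
\end{equation}
uniformly on bounded subsets of each of the following spaces:
\[
H^{-1/16}:\ (J,p)=(1,\tfrac74);\qquad H^{1/4}:\ (J,p)=(1,3);\qquad
H^k,\ k\in\mathbb N:\ (J,p)=(k+1,2k+3).
\]
The first case is (\ref{exp}). In the second, (\ref{ric}) and $|w|\le1$ give
$\|w\|_4+\|\G^tq\|_4\le C\ka^{-1}\|q\|_4$, so that
$|\mathcal E|\le C\ka^{-3}\|q\|_4^4$.

In the third case $\hat q\in L^1$, and we iterate (\ref{ric}). The part of $\log a$
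of degree $2j$ is a sum of at most $4^j$ constant multiples of integrals
\[
\int_{\xi_1+\dots+\xi_{2j}=0}\ \prod_{e=1}^{2j-1}(i\eta_e-2\ka)^{-1}\prod_{i=1}^{2j}\hat f_i(\xi_i),
\qquad f_i\in\{q,r\},
\]
where each $\eta_e$ is a sum of some of the $\xi_i$, and the constants have modulus
at most $1$. The terms with $j\ge k+2$ add up to $O(\ka^{-2k-3})$. For
$2\le j\le k+1$, expand the symbol in $1/\ka$ through order $\ka^{-2k-2}$. Taylor's
remainder is at most $C\ka^{-2k-3}\max_i\langle\xi_i\rangle^{2k}$. The two largest
frequencies are comparable, so this remainder, and each coefficient of the expansion,
is controlled by $\|q\|_{H^k}^2\|\hat q\|_1^{2j-2}$. Thus
\[
\mathcal E(\ka)=\sum_{l=3}^{2k+2}e_l(q)\ka^{-l}+O(\ka^{-2k-3}),
\]
with $e_l$ continuous on $H^k$. For Schwartz $q$ the expansion of $\alpha(i\ka)$
contains only odd powers, by the trace formulas \cite{FT}. Hence $e_l=0$ for even
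$l$. The coefficients $b_j$ remove the odd powers, and (\ref{Lam}) follows.

Suppose now that $\K^*$ is bounded in one of the three spaces. For
$0\le s<(p-1)/2$,
\[
\int_K^\infty\ka^{2s}\Lambda\,d\ka=\int|\xi|^{2s}\chi(|\xi|/K)|\hat q|^2d\xi+O(K^{2s+1-p}),
\qquad\chi(t)=\int_0^tu^{-2s-1}\varphi(u)\,du .
\]
The function $\chi$ is bounded and strictly increasing, and $\chi(0)=0$. The left
side depends only on $a$. So boundedness and equicontinuity in $H^s$ pass from $\K$
to $\K^*$. If $p=2J+1$, we may also multiply (\ref{Lam}) by $\ka^p$ and let
$\ka\to\infty$. By monotone convergence, boundedness in $H^J$ passes to $\K^*$.
Applying these steps in succession, starting from $H^{-1/16}$, covers
$s\in[0,\frac14]$, then $s\in(\frac14,1)$, and then $s\in[k,k+1)$ for each $k\ge1$.
\end{proof}

\sect{III. GENERATION OF THE AKNS FLOWS FOR ROUGH DATA}

\subs{A. Rational dispersion}

Consider a phase $\vartheta=\sum_jz_j/(\la-\zeta_j)$ with finitely many nonreal poles.
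On the open subset of $H$ where all $a(\zeta_j)\ne0$, put
\begin{equation}\label{rat}
P=M\sigma_3M^{-1},\qquad V=i\sum_j\frac{z_jP(\zeta_j)}{\la-\zeta_j},\qquad
iQ_t=\sum_jz_j[\sigma_3,P(\zeta_j)] .
\end{equation}
Since $P_x=[U,P]$, the last equation is the flatness condition for $V$. Since
$V^\sharp=V$, it respects $r=\nu\bar q$. By Lemma~\ref{jost} it is an ordinary
differential equation in $H$ with a locally Lipschitz right side.

We have $V\to i\vartheta\sigma_3$ as $x\to\pm\infty$, so Lemma~\ref{flat} applies and
$a$ is conserved. By Lemma~\ref{iso} the solution stays bounded in $H$. The values
$a(\zeta_j)$ are fixed, so the right side stays bounded too, and the solution is
global. Denote the time-one map by $\Psi_\vartheta$. It is continuous in $H$, and
$\Psi_\vartheta q$ is linked to $q$ by $\vartheta$ away from the poles. Moreover $T$
is holomorphic at $\infty$ and $T(\infty)=I$, because $V$ vanishes there.

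\subs{B. Comparison of two fields linked on a large disc}

The bound (\ref{Mbound}) is not integrable across the real axis, but its square root
is. We therefore use the following inequality of Hardy and Littlewood (see
\cite{FS}).

\begin{lemma}\label{HL}
If $u\ge0$ is continuous and subharmonic on a disc $D$ with center $\la_0$, then
$u(\la_0)^{1/2}\le16|D|^{-1}\int_Du^{1/2}dA$.
\end{lemma}

\begin{proof}
We may assume that $D$ is the unit disc and that $u$ is continuous on its closure.
Let $z$ maximize $(1-|z|)^4u(z)$, and put $t=1-|z|$. On the disc of radius $t/2$
about $z$ we have $u\le16u(z)$. The mean value inequality on that disc gives
$u(z)\le16(\pi t^2)^{-1}u(z)^{1/2}\int_Du^{1/2}$. Finally $u(0)\le t^4u(z)$.
\end{proof}

In the next two statements $q$ and $\tilde q$ are linked, and both have $H$-norm at
most $R$.

\begin{lemma}\label{rec}
Let $\la$ be nonreal with $a(\la)\neq0$. If $\varepsilon=\|T(\la)-I\|\le1$ and
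$\|\la[\sigma_3,T]\|_2\le B$, then
\begin{equation}\label{Z}
\big\|T_x-i\la[\sigma_3,T]-i(\tilde Q-Q)\big\|_H\le C_{R,B}\,\varepsilon^{\beta/2}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{T}), $T\in\B^1$ and $T_x=\tilde UT-TU$. So the matrix in (\ref{Z}) equals
$i\tilde Q(T-I)-i(T-I)Q$. By (\ref{prod}) its norm is at most
$CR(L\varepsilon+L^{-\beta}\|T_x\|_H)$. Taking $L$ large in terms of $R$ gives
$\|T_x\|_H\le C_{R,B}$. Now take $L=\varepsilon^{-1/2}$.
\end{proof}

\begin{proposition}\label{high}
Let the link hold on the disc $|\la-\la_0|<K$, where $K\ge K_0(R)$ and
$|\la_0|\le2K$, and let $|\theta|\le\eta$ on this disc. Then
\begin{equation}\label{Tclose}
\ell(T(\la_0))\le C(\delta_K+\eta).
\end{equation}
If $\la_0=0$, then also
\begin{equation}\label{qclose}
\|\tilde q-q\|_{H^{-1}}\le C_R(\delta_K+\eta)^{\beta/2}.
\end{equation}
\end{proposition}

\begin{proof}
The adjugate $M'$ of $M$ has $\ell(M')=\ell(M)$, and $MM'=aI$. Hence
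$\log(1+|a-1|)\le2\ell(M)$. Also $1+|a^{-1}-1|\le e^{\alpha}(1+|a-1|)$. Therefore
$\ell(M^{-1})\le3\ell(M)+\alpha$. From (\ref{T}) and (\ref{Mbound}) we get, almost
everywhere on the disc,
\[
\ell(T(\la))\le C\delta_K\frac K{|y|}+\eta+\alpha(\la).
\]
At $\la=iK$ we have $|a-1|\le C\delta_K$, so $\alpha(iK)\le C\delta_K$ once $K_0$ is
large enough. By (\ref{mean}), the average of $\alpha$ over the disc is at most
$C\delta_K$. The average of $(K/|y|)^{1/2}$ is bounded by an absolute constant.
Lemma~\ref{HL}, applied to $u=\ell(T)$, now gives (\ref{Tclose}).

Estimate (\ref{qclose}) is trivial unless $\delta_K+\eta$ is small. In that case apply
(\ref{Z}) at nonreal points $\la\to0$. Take the $(1,2)$ entry, and use
$\|(\partial_x-2i\la)T_{12}\|_{H^{-1}}\le C\|T-I\|$.
\end{proof}

Note that nothing is assumed about the phase outside the disc.

\subs{C. Proof of Theorem \ref{t1}}

{\it Uniqueness.} Two fields linked to $q$ by $\theta$ on $\C$ are linked to each
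other by the phase $0$. They coincide, by (\ref{qclose}) with $K\to\infty$. Once
existence is known, this also gives the group law.

{\it Existence.} Let $\K\subset H^s$ be compact. By Lemma~\ref{iso}, $\K^*$ is bounded
and equicontinuous in $H^s$. For each large integer $K$, choose a rational phase
$\vartheta_K$ as in Sec.~III.A, with poles $\pm i\tau_j$, $\tau_j>2K$, such that
\[
|\theta-\vartheta_K|\le1/K\qquad\text{on }|\la|\le K .
\]
This is possible by the Hahn--Banach theorem. Indeed, a measure on the closed disc
that annihilates all $1/(\la-i\tau)$ with $\tau>2K$ has vanishing Cauchy transform
outside the disc, and so it annihilates $\theta$. Averaging an approximant
$\vartheta(\la)$ with $\overline{\vartheta(\bar\la)}$ makes it a phase. At the poles
$|a-1|\le\frac12$ for all $q\in\K$, so $q_K=\Psi_{\vartheta_K}q\in\K^*$ is defined.

For $K'>K$, the field $q_{K'}$ is linked to $q_K$ on $|\la|<K$ by
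$\vartheta_{K'}-\vartheta_K$, whose modulus there is at most $2/K$. By
(\ref{qclose}), the sequence $q_K$ is Cauchy in $H^{-1}$, uniformly for $q\in\K$. It is
therefore uniformly Cauchy in $H^s$. Call its limit $\Phi_\theta q$. By
Lemma~\ref{jost} the limit has the same $a$ as $q$.

Let $T_K$ be the matrix linking $q_K$ to $q$. Applying (\ref{Tclose}) on discs of
radius $K/2$, we find that
\[
\sup_{K'>K}\ \sup_{|\la|\le K/2}\|T_{K'}T_K^{-1}-I\|\to0\qquad(K\to\infty).
\]
So $T_K$ converges locally uniformly to an entire $\B$-valued function. By
Lemma~\ref{jost} the limit is the matrix (\ref{T}) for $\tilde q=\Phi_\theta q$. This
is the required link.

{\it Continuity.} On $\K$ the map $\Phi_\theta$ is a uniform limit of maps that are
continuous into $H$ and take values in $\K^*$. So it is continuous into $H^s$. If
$\theta_j\to\theta$, then $\Phi_{\theta_j}q$ is linked to $\Phi_\theta q$ by
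$\theta_j-\theta$. In (\ref{qclose}) let first $j\to\infty$ and then $K\to\infty$.
This shows that $\Phi_{\theta_j}\to\Phi_\theta$ uniformly on $\K$, in $H^{-1}$ and
hence in $H^s$. The norm bound is Lemma~\ref{iso}. \qed

\sect{IV. FLOWS WITH NONHOLONOMIC DEFORMATIONS}

\subs{A. Comparison of two fields linked outside a small disc}

At low frequency the scaling gives no smallness, and Lemma~\ref{jost} is not enough.
We use instead the structure expressed by (\ref{energy}). For $0<\rho<1$ define
\[
\mu(\rho)=\begin{cases}\rho\,(1+\alpha(i\rho)),&\nu=1,\\[1mm]
\displaystyle\rho+\exp\Big(C_R(1+\alpha(i\rho))-\frac12\int_\rho^1e^{-2\alpha(i\tau)}\frac{d\tau}\tau\Big),&\nu=-1,
\end{cases}
\]
where the constant $C_R$ is fixed in the proof below.

\begin{proposition}\label{low}
Let $\|q\|_H,\|\tilde q\|_H\le R$. Suppose that $\tilde q$ is linked to $q$ by
$\theta$ on $\{|\la|>\rho/2\}\cup\{\infty\}$, with $|\theta|\le1$ there and
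$T(\infty)=I$. Then for every $\ka\ge2\mu(\rho)$,
\begin{equation}\label{lowest}
\|\tilde q-q\|_{L^2}^2\le C\ka\,\alpha(i\ka),\qquad
\sup_{|\la|\ge\ka}\|\la(T(\la)-I)\|\le C\big(\ka+\sqrt{\ka\,\alpha(i\ka)}\big).
\end{equation}
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{Tsup}
|T(x,\la)|\le C\qquad\text{for all $x$ and all }|\la|\ge\mu(\rho).
\end{equation}
Fix $x$.

{\it Step 1: (\ref{Tsup}) for $\nu=1$.} The columns of $M$ and $\tilde M$ have length
at most $1$. So the subharmonic function $v=\log|T|\ge0$ satisfies
$v\le C+\alpha$. Averaging over discs of radius $\rho/2$ and using (\ref{mean}), we get
$v\le C(1+\alpha(i\rho))$ on $|\la|=\rho$. On the real axis, $T^\sharp=T$ and
$\det T=1$ mean that $T$ is unitary, so $v=0$. In each of the regions
$\{|\la|>\rho,\ \pm y>0\}$ the semicircle has harmonic measure
\[
\frac2\pi\Big|\arg\frac{\la-\rho}{\la+\rho}\Big|\le\frac{C\rho}{|\la|}.
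\]
The maximum principle gives $v\le C\mu(\rho)/|\la|$.

{\it Step 2: (\ref{Tsup}) for $\nu=-1$.} Since $E\ge1$, the function $f=m_2/m_1$ maps
the upper half-plane into the unit disc. For $\tau>0$ put $f_\tau=f(i\tau)$ and
\[
g_\tau=\frac1{\sqrt{1-|f_\tau|^2}}\begin{pmatrix}1&-\bar f_\tau\\-f_\tau&1\end{pmatrix}\in SU(1,1),
\qquad g_\tau M=\begin{pmatrix}A_1&B_2\\B_1&A_2\end{pmatrix}.
\]
Then $|A_j|^2-|B_j|^2\ge1$ and $B_1(i\tau)=0$. Hence $h=\log|A_1A_2|$ is nonnegative
and harmonic, and $h(i\tau)=\alpha(i\tau)$. Both $g_\tau M$ and its inverse have norm
at most $2e^h$, because $|a|\ge1$. Since $g_\tau^\sharp=g_\tau$, these bounds reflect
to the lower half-plane.

Take $\tau=\rho$, and let $T_1=\tilde g_\rho Tg_\rho^{-1}$. Then
$\log|T_1|\le C+h+\tilde h$. As in Step 1, $\log|T_1|\le C(1+\alpha(i\rho))$ on
$|\la|=\rho$, and so also outside this circle. We have $\det T_1=1$ and
$g_\rho Tg_\rho^{-1}=T_1(\infty)^{-1}T_1$. The Schwarz lemma therefore gives
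\begin{equation}\label{schwarz}
|T(\la)-I|\le e^{C(1+\alpha(i\rho))}\,\frac{\rho\,|g_\rho|^2}{|\la|}\quad(|\la|\ge\rho),
\qquad |g_\tau|^2=\frac{1+|f_\tau|}{1-|f_\tau|}.
\end{equation}

It remains to bound $\rho|g_\rho|^2$. For any $\tau$, regard $F=B_1/A_1$ as a function
of $z=(\la-i\tau)/(\la+i\tau)$. Then $F(0)=0$ and $1-|F|^2\ge|A_1|^{-2}$. By Jensen's
inequality, the mean of $1-|F|^2$ over any circle $|z|=\text{const}<1$ is at least
$|A_1(i\tau)|^{-2}\ge e^{-2\alpha(i\tau)}$. By Parseval's identity,
$|F'(0)|^2\le1-e^{-2\alpha(i\tau)}$. Since $F=(f-f_\tau)/(1-\bar f_\tau f)$, we obtain
\[
\Big|\frac d{d\tau}\log|g_\tau|^2\Big|\le\frac{2|f'(i\tau)|}{1-|f_\tau|^2}
=\frac{|F'(0)|}\tau\le\frac{1-\frac12e^{-2\alpha(i\tau)}}\tau .
\]
At $\tau=1$ we have $|g_1|^2\le2|M(x,i)|^2$, which is bounded in terms of $R$.
Integrate from $\rho$ to $1$ and insert the result in (\ref{schwarz}). For a suitable
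$C_R$ this gives $|T-I|\le\mu(\rho)/|\la|$.

{\it Step 3: the $L^2$ bound.} Let $y>0$, $a(\la)\neq0$ and $|\la|\ge\mu(\rho)$. By
(\ref{T}), $Tm=e^{i\theta}\tilde m$. Hence
\[
|T_{21}m_1|\le|T||m_2|+|T||m|\frac{|\tilde m_2|}{|\tilde m|},\qquad|T_{21}m_2|\le|T||m_2|.
\]
Adding these and using (\ref{Tsup}), we get
$|T_{21}|\le C(|m_2|/|m|+|\tilde m_2|/|\tilde m|)$. The second column gives the
corresponding bound for $T_{12}$. By (\ref{energy}) and symmetry, the subharmonic
function $u=\|[\sigma_3,T]\|_2$ satisfies $u\le C(\alpha/|y|)^{1/2}$.

Apply Lemma~\ref{HL} on discs of radius $\ka/2$ centered on $|\la|=\ka$. Writing
$\langle\cdot\rangle$ for the average over such a disc, H\"older's inequality and
(\ref{mean}) give
\[
u^{1/2}\le C\langle\alpha\rangle^{1/4}\langle|y|^{-1/3}\rangle^{3/4}\le C(\alpha(i\ka)/\ka)^{1/4}.
\]
The function $\la(T-I)$ is holomorphic at infinity. So the maximum principle gives,
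for $|\la|\ge\ka$,
\[
\|\la[\sigma_3,T]\|_2\le C\sqrt{\ka\,\alpha(i\ka)},\qquad\sup_x|\la(T-I)|\le C\ka .
\]
This is the second estimate in (\ref{lowest}). Finally let $\la\to i\infty$ in
(\ref{Z}). Since $T_x\to0$ in the sense of distributions,
$\tilde Q-Q=-\lim\la[\sigma_3,T]$. The first estimate follows.
\end{proof}

\subs{B. Construction of the deformed flows}

We prove Theorem~\ref{t2}, leaving its last sentence to Sec.~IV.C. Condition
(\ref{adm}) involves only $a$, so it is preserved by links. For $q\in\A^s$ we have
\begin{equation}\label{two}
\liminf_{\ka\downarrow0}\ka\,\alpha(i\ka)=0,\qquad\liminf_{\rho\downarrow0}\mu(\rho)=0 .
\end{equation}
For $\nu=1$ this is the definition. For $\nu=-1$ there are $\rho_j\to0$ with
$\alpha(i\rho_j)\le B$. Harnack's inequality gives $\alpha(i\tau)\le2B$ on
$[\rho_j,2\rho_j]$. So the integral in the definition of $\mu$ diverges, and
$\mu(\rho_j)\to0$.

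{\it Uniqueness.} Let two fields in $\A^s$ be linked by the phase $0$ on $\C^*$.
Estimate (\ref{Tclose}), with $K=|\la_0|/2$, shows that $T(\la_0)\to I$ as
$\la_0\to\infty$. So $T$ is holomorphic at infinity, and Proposition~\ref{low} applies
for every $\rho$. By (\ref{two}) the fields coincide.

{\it Existence.} Split the Laurent series as $\theta=\theta_++\theta_-$, with
$\theta_+$ entire and $\theta_-(\infty)=0$. We will set
$\Phi_\theta=\Phi_{\theta_+}\Phi_{\theta_-}$, so by Theorem~\ref{t1} it suffices to
treat $\theta=\theta_-$.

The zeros of $a$ are isolated in the upper half-plane. The Hahn--Banach argument of
Sec.~III.C therefore gives rational phases $\vartheta_k$ with the following
properties. Their poles lie on the imaginary axis, tend to $0$, and avoid the zeros of
$a$. They converge to $\theta$ locally uniformly on $\C^*\cup\{\infty\}$.

The fields $q_k=\Psi_{\vartheta_k}q$ lie in $\{q\}^*$. For any $\rho$ and all large
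$k,k'$, the pair $q_k,q_{k'}$ satisfies the hypotheses of Proposition~\ref{low}. By
(\ref{two}) we can choose first $\ka$, and then $\rho$, so that the right sides in
(\ref{lowest}) are as small as we like. Thus $q_k-q$ is Cauchy in $L^2$, and $q_k$ is
Cauchy in $H^s$ by Lemma~\ref{iso}. The matrices $T_k$ converge locally uniformly on
$\C^*\cup\{\infty\}$. As before, the limit $\Phi_\theta q$ is linked to $q$ by
$\theta$. Moreover $T(\infty)=I$.

{\it Continuity.} Fix $q\in\A^s$, a phase $\theta=\theta_-$, and $\varepsilon>0$. Let
$R$ bound the $H$-norm on the isospectral sets of all fields near $q$. Choose $\ka$,
then $\rho$, and then a rational phase $\vartheta$ with poles in $|\la|<\rho/4$, so
that
\[
\ka\,\alpha(i\ka)<\varepsilon^2,\qquad2\mu(\rho)<\ka,\qquad
\sup_{|\la|\ge\rho/2}|\theta-\vartheta|<1,\qquad a\ne0\text{ at the poles of }\vartheta .
\]
These conditions persist for $(\theta',q')$ near $(\theta,q)$. For such pairs with
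$q'\in\A^s$, Proposition~\ref{low} gives
$\|\Phi_{\theta'}q'-\Psi_\vartheta q'\|_{L^2}\le C\varepsilon$. Since $\Psi_\vartheta$
is continuous in $H$, so is $(\theta,q)\mapsto\Phi_\theta q$. Lemma~\ref{iso} upgrades
this to $H^s$ and gives the norm bound. The group law follows from uniqueness. \qed

\subs{C. Classical solutions}

By Lemma~\ref{flat}, a classical solution $q(t)$ is linked to $q(0)$ by $\theta(t)$,
on $\C$ if $n=0$ and on $\C^*$ if $n\ge1$. This proves the uniqueness statements in
Theorem~\ref{t3}(a),(b). It remains to produce a dense set of classical solutions.

For this we use the classical inverse scattering theorem \cite{BC,FT,Zh}. Call a
Schwartz field {\it generic} if $a$ has no real zeros and only simple zeros $\la_j$ in
the upper half-plane. For $\nu=-1$ this always holds, and there are no $\la_j$. Let
$Y=M\operatorname{diag}(1,1/a)$ for $y>0$, and $Y=Y^\sharp$ for $y<0$. Then $Y$ is the
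unique solution of the Riemann--Hilbert problem with $Y(\infty)=I$ and
\[
Y_+=Y_-\begin{pmatrix}1&\Gamma e^{2i\la x}\\ \nu\bar\Gamma e^{-2i\la x}&1+\nu|\Gamma|^2\end{pmatrix}\text{ on }\R,\qquad
\operatorname*{Res}_{\la_j}Y=\lim_{\la\to\la_j}Y\begin{pmatrix}0&\gamma_je^{2i\la_jx}\\0&0\end{pmatrix},
\]
together with the symmetric conditions at $\bar\la_j$. The map
$q\mapsto(\Gamma,\la_j,\gamma_j)$ is a bijection, smooth in both directions, from the
generic fields onto the following data: a Schwartz function $\Gamma$, with
$\sup|\Gamma|<1$ if $\nu=-1$; and, if $\nu=1$, finitely many distinct $\la_j$ with
constants $\gamma_j\ne0$. The field is recovered as
$Q=-\lim_{\la\to\infty}\la[\sigma_3,Y]$. Let $\mathcal D$ be the set of generic fields
whose reflection coefficient $\Gamma$ vanishes near $\la=0$.

{\it Solutions with data in $\mathcal D$.} Replace $\Gamma$ by
$\Gamma e^{2i\theta(t,\la)}$ and $\gamma_j$ by $\gamma_je^{2i\theta(t,\la_j)}$. These
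are again admissible data. By the usual dressing argument,
$Ye^{i(\la x+\theta)\sigma_3}$ has jumps and residue conditions independent of $x$ and
$t$. Hence $V=Y_tY^{-1}+i\theta_tP$ is holomorphic on $\C^*$ and satisfies the flatness
condition.

Near $0$ the matrix $Y$ is holomorphic. At infinity $Y_tY^{-1}\to0$, and $P$ has the
expansion $\mathcal P$. By Liouville's theorem, $V$ has the form (\ref{V}), where
$\sum\la^{-j}G^{(j)}$ is the principal part of $\theta_tP$ at $0$. For real $\la$ near
$0$ the left and right Jost solutions differ by a diagonal factor, so $P$ can be
computed from either. Therefore all Taylor coefficients of $P-\sigma_3$ at $0$ are
Schwartz functions of $x$. Thus we have a global classical solution.

{\it Generic fields are dense.} Let $\nu=1$ and $q\in C_c^\infty$. Then $a$ is entire
and has finitely many zeros with $y\ge0$. At these zeros the entire function
$b=a\Gamma$ does not vanish. Take $\psi\in C_c^\infty$, supported to the right of
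$\operatorname{supp}q$, with $\int\bar\psi e^{2i\la x}dx\neq0$ at these zeros. For
small $\epsilon\in\C$,
\[
a(\la;q+\epsilon\psi)=a(\la)+i\bar\epsilon\,b(\la)\int\bar\psi e^{2i\la x}dx+O(|\epsilon|^2).
\]
The new zeros with $y\ge0$ lie near the old ones. By the implicit function theorem
they are the solutions of $\epsilon=\phi(\la)$, for a smooth map $\phi$. By Sard's
theorem, almost every $\epsilon$ is a regular value of $\phi$ outside $\phi(\R)$. For
such $\epsilon$ the field $q+\epsilon\psi$ is generic.

{\it $\mathcal D$ is dense.} Let $q$ be generic. Define $q_\rho\in\mathcal D$ by
multiplying $\Gamma$ by a smooth function with values in $[0,1]$ that vanishes near $0$
and equals $1$ for $|\la|\ge\rho$, keeping $\la_j$ and $\gamma_j$. Then $Y_\rho Y^{-1}$
has no poles and jumps only on $[-\rho,\rho]$. Cauchy's formula gives
\[
|q_\rho(x)-q(x)|\le C\int_{-\rho}^\rho|Y_{\rho,-}(x,\la)|\,d\la .
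\]
If $\nu=1$, the integrand is at most $C(1+\sup|\Gamma|)$, because the columns of $M$
have length at most $1$ and $|a|^{-2}=1+|\Gamma|^2$ on $\R$. If $\nu=-1$, the standard
bound $\|Y_{\rho,-}-I\|_{L^2(d\la)}\le C\|\Gamma\|_2/(1-\sup|\Gamma|)$ holds \cite{DZ}.
So $q_\rho\to q$ uniformly as $\rho\to0$. By the trace formulas \cite{FT}, every
polynomial conserved quantity of $q_\rho$ converges to that of $q$. In particular
$\|q_\rho\|_2\to\|q\|_2$, and $q_\rho$ is bounded in every $H^k$. Hence $q_\rho\to q$
in $L^2$, and then in $H^s$.

On $\mathcal D$ we have $|a(0)|=1$, so $\mathcal D\subset\A^s$. Together with the
continuity in Theorems~\ref{t1} and~\ref{t2}, this proves Theorem~\ref{t3}(b) and the
extension statement in (a). If $n=0$ and $q_0\in H^\infty$, approximate $q_0$ by
elements of $\mathcal D$ in $H^s$ with $s$ large, and pass to the limit in
(\ref{sys}). This completes (a).

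Finally, the set of $q\in H^s$ with $\liminf_{\rho\downarrow0}\alpha(i\rho)=0$ is a
$G_\delta$, because $\alpha(i\rho)$ is continuous in $q$ with values in $[0,\infty]$.
It contains $\mathcal D$ and is contained in $\A^s$. This completes
Theorem~\ref{t2}. \qed

\sect{V. SIMPLE EXAMPLES AND THE OPTIMAL THRESHOLD}

\subs{A. Higher NLS and mKdV equations}

The choices $\theta=2t\la^2$ and $\theta=-4t\la^3$ give
\[
iq_t=q_{xx}+2\nu|q|^2q,\qquad q_t=q_{xxx}+6\nu|q|^2q_x .
\]
For these two equations we obtain a new proof of the well-posedness theorem of
\cite{HKV}. The first new case is $\theta=8t\la^4$:
\[
iq_t+q_{xxxx}+8qrq_{xx}+2q^2r_{xx}+6rq_x^2+4qq_xr_x+6q^3r^2=0 .
\]
It is globally well-posed in $H^s$ for $s>-\frac12$; the result of \cite{Ad} requires
$s\ge\frac12$.

The symmetry $M(\la;\bar q)=\sigma_3\overline{M(-\bar\la;q)}\sigma_3$ and the uniqueness
of links show that odd phases preserve real fields. So Theorem~\ref{t3}(a) also covers
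the whole real mKdV hierarchy, with either sign.

\subs{B. The deformed NLS equation}

Taking $c_2=2$ and $n=1$ gives
\[
iq_t-q_{xx}-2\nu|q|^2q=2G_{12},\qquad G_x=i[Q,G],\qquad G\to c_{-1}(t)\sigma_3 .
\]
This is the NLS--Maxwell--Bloch system in the sharp-line limit. It is globally
well-posed on $\A^s$, and so are all its higher deformations. For $\nu=1$, a single
soliton with eigenvalue $\la_1$ has its center at
$x=\text{const}-\operatorname{Im}\theta(t,\la_1)/\operatorname{Im}\la_1$. These are the
accelerated solitons of \cite{Ku}. They belong to $\mathcal D$, so by
Theorem~\ref{t2} nearby rough data in $\A^s$ stay close to them on every bounded time
interval.

\subs{C. The SG equation}

Take $\nu=1$, $\theta=-t/(4\la)$ and a real field $q=u_x/2$ with $u(-\infty)=0$. Then
$G=-\frac14(\sigma_3\cos u+\sigma_2\sin u)$, and (\ref{sys}) becomes $u_{xt}=\sin u$.
Rapidly decaying solutions must satisfy the constraint $\int\sin u\,dx=0$.
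Theorem~\ref{t2} extends their flow continuously to all real $q\in\A^s$, with no such
constraint. The case $\nu=-1$ gives the sinh-Gordon equation.

\subs{D. Proof of Theorem \ref{t3}(c)}

We follow the mechanism of \cite[Appendix A]{HKV}: the flow creates a nonzero mean,
which scaling then amplifies. Let $\hat f$ be smooth, positive on $(1,3)$ and zero
elsewhere. Let $f(t)$ be its evolution under the linear part of $q_t=X_N(q)$. Let
$q(t)$ be the Schwartz solution with $q(0)=\varepsilon f_x$, where $\varepsilon$ is
small. Then $q(t)=\varepsilon f_x(t)+O(\varepsilon^2)$ in $L^1$ for fixed $t$.

Since $\theta(t,0)=0$, the quantity
\[
b(0)=i\int q\,dx-i\iiint_{x_1>x_2>x_3}q(x_1)r(x_2)q(x_3)+O(\|q\|_1^5)
\]
is conserved. Hence
\[
\int q(t)\,dx=\varepsilon^3\big(B(t)-B(0)\big)+O(\varepsilon^4),\qquad
B(t)=-\nu\int\bar f_x(t)f(t)^2\,dx .
\]
Now $B(0)$ is a nonzero multiple of $\int\xi\hat f\,(\hat f*\hat f)\,d\xi>0$. For
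$N\ge2$, stationary phase gives $\|f(t)\|_\infty\to0$, and so $B(t)\to0$. Thus there is
a time $t_0$ such that $\hat q(t_0,0)\ne0$ for all small $\varepsilon>0$.

Rescale to $q_L=Lq(L^Nt,Lx)$, so that $\hat q_L(t,\xi)=\hat q(L^Nt,\xi/L)$. Then
$\|q_L(0)\|_{H^s}\le C\varepsilon L^{s+1/2}$. On the other hand,
$\hat q_L(t_0L^{-N},\cdot)$ tends locally uniformly to a nonzero constant as
$L\to\infty$. If $s<-\frac12$, the data tend to $0$ in $H^s$ while the solutions at
times $t_0L^{-N}$ do not. If $s=-\frac12$, the data have norm $O(\varepsilon)$ while the
norms of the solutions at those times tend to infinity. In both cases continuity fails
at $(t,q)=(0,0)$. \qed

\sect{VI. THE PRESENT RESULTS IN THE BACKGROUND OF EARLIER WORK}

The system (\ref{sys}) is Kundu's \cite{Ku}; see also \cite{KSN}. It grew out of the
sixth-order KdV equation \cite{KKSST,Kup}. The Hamiltonian structure of such
deformations was studied in \cite{KKVV}. These works are algebraic and do not address
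general initial data.

The closest analytic result is \cite{HKV}, which proves Theorem~\ref{t3}(a) and (c) for
the NLS and complex mKdV equations. It also observes norm inflation for other members
of the hierarchy, so (c) is included here mainly for completeness. The well-posedness
proof in \cite{HKV} uses the method of commuting flows of Killip and Vi\c san
\cite{KV}, with local smoothing and tightness estimates derived separately for the two
equations. We have taken from these papers the approximation by flows of the type
(\ref{rat}) and the use of equicontinuity. Proposition~\ref{high} replaces the
smoothing and tightness estimates, and it serves all equations at once. We do not
recover the local smoothing theorems of \cite{HKV}.

For $N=2j$, Adams \cite{Ad} proved global well-posedness in $H^s$ for $s\ge(j-1)/2$.
For the real equation of order $N=2j+1$, Gr\"unrock \cite{Gr} proved local
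well-posedness for $s\ge(2j-1)/4$, and global results at higher regularity. These
thresholds are the limits of contraction arguments, and those papers also treat other
scales of spaces. Theorem~\ref{t3} lowers both thresholds to $s>-\frac12$, with
continuous dependence. Klaus, Koch and Liu \cite{KKL} proved that the KdV hierarchy is
well-posed in $H^{-1}$, working with the real Gardner hierarchy in $L^2$ and using Kato
smoothing. Liao and Wegner \cite{LW} treat the NLS hierarchy with nonzero boundary
conditions. Kotani, Wang, Xu and Zhang \cite{KWXZ} construct group actions of the NLS
hierarchy on classes containing $W^{2N+1,\infty}$. That result needs no decay, but its
regularity requirement grows with $N$.

Among negative flows, Pelinovsky and Sakovich \cite{PS} solved the SG equation in
characteristic coordinates under the constraint mentioned in Sec.~V.C. Li and Miller
\cite{LM} analyzed the sharp-line Maxwell--Bloch system and the slowly decaying tails
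that it produces. Biondini, Prinari and Zhang \cite{BPZ} proved well-posedness in
$H^{1,1}$ when the line is inhomogeneously broadened. To our knowledge,
Theorem~\ref{t2} is the first well-posedness result that covers deformations of every
order.

Several of our tools have precedents. Describing an integrable flow by an entire matrix
that transports the Weyl solutions is the point of view of Remling \cite{Re}, and it
appears in the work of Kotani and collaborators \cite{KKZ}. Proposition~\ref{high} is
in the spirit of Marchenko's stability theorem for scattering data that agree on a
finite interval \cite{Ma}. Step 2 of Proposition~\ref{low} is related to the entropy
method of Bessonov and Denisov \cite{BD}. What is new here is the pair of comparison
estimates (\ref{qclose}) and (\ref{lowest}) for rough fields, and their use to construct
the flows.

\sect{VII. CONCLUDING REMARKS}

The universality of the nonlinearization scheme extends to the Cauchy problem. All
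equations of the NLS and mKdV hierarchies are well-posed in the same range of Sobolev
spaces, the one suggested by dimensional analysis. They are one-parameter subgroups of a
single continuous group action. On $\A^s$ this action extends to include all the
nonholonomic deformations.

For rough data, as in \cite{HKV}, a solution is a limit of classical solutions. Here it
is also characterized directly, by the holomorphy of the matrix (\ref{T}). We do not
claim that the deforming matrices $G^{(j)}$ exist as functions for every $q\in\A^s$.

Two questions remain open. We do not know whether condition (\ref{adm}) is necessary
when $n\ge1$. Also, our proofs use the reduction $r=\pm\bar q$, so they cover neither
the deformed KdV hierarchy nor the Kaup--Newell family of \cite{Ku}. It would be
interesting to find comparison estimates for those spectral problems.

\begin{thebibliography}{99}
\bibitem{Ku} A. Kundu, Nonlinearizing linear equations to integrable systems including
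new hierarchies with nonholonomic deformations, arXiv:0711.0878.
\bibitem{AKNS} M. J. Ablowitz, D. J. Kaup, A. C. Newell and H. Segur, Stud. Appl. Math.
{\bf 53}, 249 (1974).
\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, Sharp well-posedness for
the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi {\bf 12}, e6 (2024).
\bibitem{Ad} J. Adams, Well-posedness for the NLS hierarchy, J. Evol. Equ. {\bf 24}, 88
(2024).
\bibitem{Gr} A. Gr\"unrock, On the hierarchies of higher order mKdV and KdV equations,
Cent. Eur. J. Math. {\bf 8}, 500 (2010).
\bibitem{KV} R. Killip and M. Vi\c san, KdV is well-posed in $H^{-1}$, Ann. of Math.
{\bf 190}, 249 (2019).
\bibitem{St} R. S. Strichartz, Multipliers on fractional Sobolev spaces, J. Math. Mech.
{\bf 16}, 1031 (1967).
\bibitem{KT} H. Koch and D. Tataru, Duke Math. J. {\bf 167}, 3207 (2018),
arXiv:1607.02534.
\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, Low regularity conservation laws for
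integrable PDE, Geom. Funct. Anal. {\bf 28}, 1062 (2018).
\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, {\it Hamiltonian Methods in the Theory
of Solitons} (Springer, 1987), Part One, Chaps. I--III.
\bibitem{FS} C. Fefferman and E. M. Stein, $H^p$ spaces of several variables, Acta Math.
{\bf 129}, 137 (1972).
\bibitem{BC} R. Beals and R. R. Coifman, Scattering and inverse scattering for first
order systems, Comm. Pure Appl. Math. {\bf 37}, 39 (1984).
\bibitem{Zh} X. Zhou, $L^2$-Sobolev space bijectivity of the scattering and inverse
scattering transforms, Comm. Pure Appl. Math. {\bf 51}, 697 (1998).
\bibitem{DZ} P. Deift and X. Zhou, Comm. Pure Appl. Math. {\bf 56}, 1029 (2003).
\bibitem{KSN} A. Kundu, R. Sahadevan and L. Nalinidevi, Nonholonomic deformation of KdV
and mKdV equations and their symmetries, hierarchies and integrability, arXiv:0811.0924.
\bibitem{KKSST} A. Karasu-Kalkanl\i, A. Karasu, A. Sakovich, S. Sakovich and R. Turhan,
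J. Math. Phys. {\bf 49}, 073516 (2008).
\bibitem{Kup} B. A. Kupershmidt, KdV6: an integrable system, Phys. Lett. A {\bf 372},
2634 (2008).
\bibitem{KKVV} P. Kersten, I. Krasil'shchik, A. Verbovetsky and R. Vitolo, Integrability
of Kupershmidt deformations, Acta Appl. Math. {\bf 109}, 75 (2010).
\bibitem{KKL} F. Klaus, H. Koch and B. Liu, Well-posedness for the KdV hierarchy,
arXiv:2309.12773.
\bibitem{LW} X. Liao and R. Wegner, Global well-posedness of the NLS hierarchy with
nonzero boundary condition, arXiv:2508.14572.
\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu and S. Zhang, Global flows for the cubic
nonlinear Schr\"odinger equation without decay assumptions, arXiv:2609.23324.
\bibitem{PS} D. Pelinovsky and A. Sakovich, Global well-posedness of the short-pulse and
sine-Gordon equations in energy space, arXiv:0809.5052.
\bibitem{LM} S. Li and P. D. Miller, On the Maxwell--Bloch system in the sharp-line limit
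without solitons, Comm. Pure Appl. Math. {\bf 77}, 457 (2024).
\bibitem{BPZ} G. Biondini, B. Prinari and Z. Zhang, Local and global well-posedness of
the Maxwell--Bloch system of equations with inhomogeneous broadening, arXiv:2407.19770.
\bibitem{Re} C. Remling, Generalized Toda flows, Trans. Amer. Math. Soc. {\bf 371} (2019).
\bibitem{KKZ} X. Kong, S. Kotani and S. Zhang, Global flows for the KdV hierarchy with
initial conditions having no restriction on Schr\"odinger spectra, arXiv:2611.29422.
\bibitem{Ma} V. A. Marchenko, Stability of the inverse problem of scattering theory,
Mat. Sb. {\bf 77}, 139 (1968).
\bibitem{BD} R. Bessonov and S. Denisov, A spectral Szeg\H o theorem on the real line,
Adv. Math. {\bf 359}, 106851 (2020).
\end{thebibliography}
\end{document}
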